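# The optimal constant in the linear stability of the Brunn–Minkowski inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A,B\subset\mathbb R^n$ be measurable sets of equal volume with $|tA+(1-t)B|=(1+\delta)|A|$. For every $n\ge2$ and $t\in(0,1)$ we determine the optimal constant $C$, as $\delta\to0$, in the estimate $|\operatorname{co}(A)\setminus A|\le C\delta|A|$. For $t=1/2$ it is $2^n/n$. This settles the problem of the optimal dependence on $t$, posed by Figalli, van Hintum and Tiba, whose bound was $\min(t,1-t)^{-O(n^8)}$. We also prove the sup-convolution conjecture of van Hintum, Spink and Tiba in all dimensions.

## 1. Introduction

We write $|\cdot|$ for outer Lebesgue measure and $\operatorname{co}$ for convex hull. Let $A,B\subset\mathbb R^n$ be measurable, let $t\in(0,1)$, and suppose that
$$0<|A|=|B|<\infty,\qquad |tA+(1-t)B|=(1+\delta)|A|. \tag{1}$$
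The Brunn–Minkowski inequality says that $\delta\ge0$. The linear stability problem is to bound $|\operatorname{co}(A)\setminus A|$ and $|\operatorname{co}(B)\setminus B|$ by multiples of $\delta|A|$ when $\delta$ is small.

### Previous results

In this list $t\le1/2$, and $\delta$ is small in terms of $n$ and $t$.

- For $n=1$ the optimal bounds follow from Freiman's $3k-4$ theorem. For $n\ge2$, Christ [C] proved qualitative stability, and Figalli and Jerison [FJ1] proved a bound with a small power of $\delta$.
- For $A=B$, Figalli and Jerison [FJ2] proved a linear bound when $n\le3$ and $t=1/2$. Van Hintum, Spink and Tiba [HST2] proved it in general, with constant $(4n)^{5n}/t$. They showed that at $t=1/2$ the constant must be at least $2^n/n$.
- For distinct sets, the planar case is in [HST4]. The best general result is due to Figalli, van Hintum and Tiba [FHT]:
$$|\operatorname{co}(A)\setminus A|+|\operatorname{co}(B)\setminus B|\le t^{-cn^8}\delta|A|.$$
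They left the optimal form of this estimate as a conjecture [FHT, Conjecture 14.1].
- The exact constant was known when $n\le4$, $t=1/2$, and $A,B$ are hypographs of functions over a common convex domain [HST3].

### New results

For $n\ge2$ and $t\in(0,1)$, with $x_+=\max(x,0)$, define
$$p_n(t)=n\sum_{j\ge1}\left[(1-jt)_+^{\,n-1}-\Big(1-\frac{jt}{1-t}\Big)_+^{n-1}\right],\qquad \kappa_n(t)=t\,p_n(t).$$
Every term is nonnegative and the first is positive. For $t\ge1/2$ the formula reduces to $\kappa_n(t)=nt(1-t)^{n-1}$.

**Theorem 1.** *Let $n\ge2$ and $t\in(0,1)$.*

*(a) For every $\varepsilon>0$ there is $d=d(n,t,\varepsilon)>0$ such that (1) with $\delta<d$ implies*
$$(\kappa_n(t)-\varepsilon)\,|\operatorname{co}(A)\setminus A|\le\delta|A|.$$

*(b) There are compact sets satisfying (1), with $\delta>0$ arbitrarily small, for which $\kappa_n(t)\,|\operatorname{co}(A)\setminus A|\ge\delta|A|$. For $t=1/2$ one can take $A=B$.*

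Thus the optimal constants as $\delta\to0$ are $1/\kappa_n(t)$ for $A$ and $1/\kappa_n(1-t)$ for $B$. The $\varepsilon$ cannot in general be removed (Section 5). Our proof uses compactness and gives no explicit value of $d$.

**Corollary 2.** *Let $n\ge 2$, $t\le1/2$ and $\varepsilon>0$. If (1) holds and $\delta$ is small in terms of $n,t,\varepsilon$, then*
$$|\operatorname{co}(A)\setminus A|\le\frac{2^{n+2}}{n}\cdot\frac{\delta}{t}\,|A|,\qquad |\operatorname{co}(B)\setminus B|\le\frac{1+\varepsilon}{n(1-t)}\cdot\frac{\delta}{t^{n-1}}\,|B|.$$
*Both powers of $t$ are optimal.*

For a function $f$ on a convex set, let $\operatorname{co}(f)$ be its least concave majorant. Let $f^{*N}(z)$ be the supremum of $\frac1N\sum_{i=1}^N f(x_i)$ over all $x_1,\dots,x_N$ with average $z$. The next statement is Conjecture 1.2 of [HST3], where it was proved for $k\le3$ and the constant was shown to be best possible. As there, integrals are upper Lebesgue integrals.

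**Theorem 3.** *Let $k,N\ge1$, and let $f$ be a bounded measurable function on a convex body $C\subset\mathbb R^k$. Then*
$$\int_C(f^{*N}-f)\ \ge\ \frac{k+1}{N^{k+1}}\big(1^k+\dots+(N-1)^k\big)\int_C(\operatorname{co}(f)-f).$$

### Method

We start from the key idea of van Hintum, Spink and Tiba's work on sets of small doubling in $\mathbb Z^k$ [HST1, Sections 5.8 and 6]; see also [HST2]. The sumset contains a large core of its convex hull. One therefore cuts the hull into simplices with a common central vertex and studies the thin boundary layer of each. The thickness of the missing layer is controlled by an infimum convolution, and the vertices, which belong to the set, produce a definite gain.

We carry this out for two different sets, with no loss in the constant. There are three steps.

1. The covering argument that gives the gain in [HST1] is replaced by an optimal coupling (Section 2). This uses the hypersimplex decomposition from [HST3] and a coupling of cube slices due to Keevash and Lim [KL].
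2. The coupling is transferred to arbitrary nearly full subsets of a simplex, one face at a time (Section 3).
3. The second set is cut into pieces matching the simplices, by semi-discrete optimal transport (Section 4).

Apart from textbook facts, Theorem 1 relies only on the following qualitative consequence of [FJ1, Theorem 1.3]. Put
$$e(A,B)=\big||A|-1\big|+\big||B|-1\big|+\big||tA+(1-t)B|-1\big|.$$

**Theorem FJ.** *Given $n\ge2$, $t\in(0,1)$ and $\omega>0$, there is $d>0$ with the following property. If $A,B\subset\mathbb R^n$ are measurable and $e(A,B)<d$, then after translating $B$ there is a convex set $M\supset A\cup B$ with $|M\setminus A|+|M\setminus B|\le\omega$.*

Throughout, we abbreviate $a=t$, $b=1-t$, $p=p_n(t)$ and $\kappa=\kappa_n(t)$.

## 2. The coupling

Let
$$Q_r=\Big\{x\in[0,1]^n:\sum x_i=r\Big\},\qquad S_r=\Big\{x\in[0,\infty)^n:\sum x_i=r\Big\}.$$
Note that $Q_1=S_1$.

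The next lemma is the continuous form of a joint mixability theorem of Keevash and Lim [KL], which arose from work of Lepsveridze and Sun [LS] on sum-free sets. The case $n=2$ is in [WW]. We claim no novelty for it and include a proof for completeness.

**Lemma 4.** *If $r,s\ge0$ and $r+s\le n$, there are random vectors $X,Y$ such that $X$, $Y$ and $X+Y$ are uniform on $Q_r$, $Q_s$ and $Q_{r+s}$ respectively.*

*Proof.* First let $n=2$. Then $Q_r=\{(r/2+\xi,r/2-\xi):|\xi|\le\ell(r)\}$, where $\ell(r)=\frac12\operatorname{dist}(r,2\mathbb Z)$. The numbers $\ell(r),\ell(s),\ell(r+s)$ satisfy the triangle inequalities. So we can choose $v,w\in\mathbb R^3$, measurably in $(r,s)$, such that $v,w,v+w$ have these lengths. Let $\Theta$ be uniform on the unit sphere of $\mathbb R^3$. By Archimedes' theorem, $u\cdot\Theta$ is uniform on $[-|u|,|u|]$ for every $u$. Take $\xi=v\cdot\Theta$ for $X$ and $\xi=w\cdot\Theta$ for $Y$.

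Now let $n$ be arbitrary. The cases $r=0$, $s=0$ and $r+s=n$ are trivial. Otherwise start from $X=\frac rn\mathbf 1+V$ and $Y=\frac sn\mathbf 1+V$, with $V$ uniform in a small ball about $0$ in the hyperplane $\sum x_i=0$. Then $X$, $Y$ and $X+Y$ have bounded densities on their slices.

Repeat the following step. Choose a pair $i<j$ uniformly. Replace $(X_i,X_j)$ and $(Y_i,Y_j)$ by a fresh sample of the two-coordinate coupling with parameters $X_i+X_j$ and $Y_i+Y_j$. These parameters sum to at most $2$ because $X+Y\in[0,1]^n$.

In this step each of $X$, $Y$ and $X+Y$ is resampled uniformly on the chord of its slice in direction $e_i-e_j$. So each density evolves by $P=\binom n2^{-1}\sum_{i<j}P_{ij}$, where $P_{ij}$ averages over these chords.

Each $P_{ij}$ is an orthogonal projection in $L^2$. Hence $0\le P\le 1$, and the powers of $P$ converge strongly to the projection onto the functions fixed by every $P_{ij}$. Such a function has zero distributional derivative in all directions $e_i-e_j$, so it is constant. All three laws therefore converge to the uniform laws. Any weak subsequential limit of the laws of $(X,Y)$ is the required coupling. ∎

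**Proposition 5.** *Let $T$ be a simplex of dimension at most $n-1$. There are random points $X,Y\in T$ and an event $E$ of probability $p=p_n(t)$ such that:*

1. *$Y$ and $tX+(1-t)Y$ are uniform on $T$;*
2. *on $E$, the point $X$ is a vertex of $T$;*
3. *the measure $\mathbb P(X\in\cdot\,,\,E^c)$ is $1-p$ times the uniform law on $T$.*

*In particular $p\le1$.*

*Proof.* For $r>0$, split a uniform point of $S_r$ into its coordinatewise integer part $V$ and fractional part $R$. Put $J_r=\sum V_i$. Let
$$L_j=\Big\{v\in\mathbb Z_{\ge0}^n:\sum v_i=j\Big\},\qquad \#L_j=\binom{j+n-1}{n-1}.$$
Given $J_r=j$, the vectors $V$ and $R$ are independent and uniform on $L_j$ and $Q_{r-j}$. With $(n-1)$-dimensional volumes,
$$\mathbb P(J_r=j)=\frac{\#L_j\,|Q_{r-j}|}{|S_r|},\qquad \mathbb EJ_r=n\sum_{j\ge1}(1-j/r)_+^{n-1}. \tag{2}$$
The second formula holds because each coordinate is at least $j$ with probability $(1-j/r)_+^{n-1}$.

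We claim that $J_r\le J_{r+1}\le J_r+1$ in the stochastic order. The first inequality follows by dilating $S_r$ to $S_{r+1}$. For the second, (2) gives
$$\mathbb P(J_{r+1}-1=j)=\frac{|S_r|}{|S_{r+1}|}\cdot\frac{j+n}{j+1}\cdot\mathbb P(J_r=j)\qquad(j\ge0).$$
The factor on the right decreases in $j$, and the remaining mass of $J_{r+1}-1$ is at $-1$. So $\mathbb P(J_{r+1}-1=j)-\mathbb P(J_r=j)$ is first nonnegative and then nonpositive as $j$ increases. This proves the claim.

Take $r=(1-t)/t$, so that $r+1=1/t$. The quantile coupling gives copies $J,J'$ of $J_r,J_{r+1}$ with $J'\in\{J,J+1\}$. Let $E=\{J'=J+1\}$. By (2), $\mathbb P(E)=\mathbb EJ_{r+1}-\mathbb EJ_r=p$.

Given $(J,J')$ with $J=j$, choose $V$ uniformly in $L_j$ and continue as follows.

- If $J'=j$, use Lemma 4 to choose $(X,R)$, independently of $V$, with $X$, $R$ and $X+R$ uniform on $Q_1$, $Q_{r-j}$ and $Q_{r+1-j}$.
- If $J'=j+1$, let $X=e_i$ with probability $(V_i+1)/(j+n)$, and choose $R$ independently and uniformly on $Q_{r-j}$. This is a step of Pólya's urn. Each $v\in L_{j+1}$ is the value of $V+X$ with probability $\sum_i v_i/((j+n)\#L_j)$, which does not depend on $v$.

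In both cases $V+R$ has the law of a uniform point of $S_r$ conditioned on its integer parts summing to $J$. Likewise $V+R+X$ has the law of a uniform point of $S_{r+1}$ conditioned on its integer parts summing to $J'$. Hence $Y=(V+R)/r$ and $tX+(1-t)Y=t(V+R+X)$ are uniform on $S_1$. This proves the proposition for $S_1$, and by affine invariance for all $(n-1)$-simplices.

If $\dim T=k<n-1$, triangulate $T\times[0,1]^{n-1-k}$ without new vertices. Choose a simplex of the triangulation with probability proportional to its volume, use its coupling, and project to $T$. The projection sends vertices to vertices and the uniform law to the uniform law. ∎

*Proof of Theorem 3.* By [HST3, Proposition 2.1], it suffices to treat the case where $C$ is a simplex, $f\le0$, and $f=0$ at the vertices. Then $\operatorname{co}(f)=0$. Take $n=k+1$ and $C=S_1$.

Split a uniform point of $S_N$ as $V+R$, and condition on $J_N=j$. Then $V$ is a sum of $j$ vertices of $C$. By repeated use of Lemma 4, $R$ can be realised as a sum of $N-j$ points, each uniform on $C$. Therefore
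$$\int_Cf^{*N}\ge\Big(1-\frac{\mathbb EJ_N}{N}\Big)\int_Cf.$$
By (2), $\mathbb EJ_N/N$ is the stated constant. ∎

## 3. Nearly full subsets of a simplex

For nonempty compact sets put
$$D(A,B)=|tA+(1-t)B|-\Phi(|A|,|B|),\qquad \Phi(u,v)=\big(tu^{1/n}+(1-t)v^{1/n}\big)^n.$$
By the Brunn–Minkowski inequality, $D\ge0$.

**Proposition 6.** *For every $\varepsilon\in(0,\kappa)$ there is $\eta>0$ with the following property. Let $T\subset\mathbb R^n$ be an $n$-simplex, let $A\subset T$ be a compact set containing its vertices, and let $B\subset\mathbb R^n$ be compact. If $|T\setminus A|\le\eta|T|$ and $\big||B|/|A|-1\big|\le\eta$, then*
$$D(A,B)\ge(\kappa-\varepsilon)|T\setminus A|.$$

*Proof.* Suppose not. By affine invariance we may fix $T$ and take counterexamples $A_k',B_k'$ with $\eta\to0$. Then $|T\setminus A_k'|>0$ and $D(A_k',B_k')\to0$. We pass to subsequences freely.

**Step 0: limit measures.** Let $\Delta_r=\{x\in[0,\infty)^{n+1}:\sum x_i=r\}$ and identify $T$ with $\Delta_1$. We measure volume in a hyperplane $\sum x_i=r$ by deleting one coordinate. The result does not depend on which coordinate is deleted. Faces are measured in the same way, and a vertex has measure $1$.

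By Theorem FJ, after translating $B_k'$ there are convex sets $M_k\supset T\cup B_k'$ with $|M_k\setminus T|\to0$. A point with a coordinate $-s<0$ spans, together with a facet of $T$, a pyramid of volume $s|T|$ outside $T$. So all coordinates of all points of $B'_k$ are at least $-o(1)$.

Let $q_k\in\mathbb R^{n+1}$ be the coordinatewise minimum of $B_k'$, and set
$$A_k=aA_k'\subset\Delta_a,\qquad B_k=b(B_k'-q_k)\subset\Delta_{b_k},\qquad b_k=b\Big(1-\sum_i q_{k,i}\Big).$$
The previous paragraph gives $\limsup b_k\le b$, and comparing volumes gives $\liminf b_k\ge b$. Thus $b_k\to b$. The set $A_k$ contains the vertices of $\Delta_a$, and $B_k$ meets every facet of $\Delta_{b_k}$.

Let $\alpha_k,\beta_k,\gamma_k$ be the volumes of
$$\Delta_a\setminus A_k,\qquad \Delta_{b_k}\setminus B_k,\qquad \Delta_{a+b_k}\setminus(A_k+B_k).$$
Put $\sigma_k=\alpha_k+\beta_k$, so that $0<\sigma_k\to0$. Let $\mu_k,\nu_k,\lambda_k$ be Lebesgue measure on these three sets, divided by $\sigma_k$. Expanding $(u^{1/n}+v^{1/n})^n$ to first order at $(|\Delta_a|,|\Delta_{b_k}|)$ gives
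$$D(A_k',B_k')=a^{1-n}\alpha_k+b^{1-n}\beta_k-\gamma_k+o(\sigma_k).$$
Since $D\ge0$, we have $\gamma_k=O(\sigma_k)$. So we may assume that $\mu_k,\nu_k,\lambda_k$ converge weakly to finite measures $\mu,\nu,\lambda$ on $\Delta_a,\Delta_b,\Delta_1$. Write $\|\cdot\|$ for total mass. The assumption $D(A'_k,B'_k)<(ap-\varepsilon)a^{-n}\alpha_k$ yields
$$\|\mu\|+\|\nu\|=1,\qquad \|\lambda\|\ge(1-p+\varepsilon/a)\,a^{1-n}\|\mu\|+b^{1-n}\|\nu\|. \tag{3}$$
We will contradict (3) by bounding $\lambda$ on each relatively open face of $\Delta_1$.

**Step 1: $\lambda$ vanishes on the relative interior.** Let $z_0$ be a relative interior point of $\Delta_1$. Fix a small ball in $\Delta_a$ around $az_0$. For all $z\in\Delta_{a+b_k}$ near $z_0$ and all $x$ in this ball, we have $z-x\in\Delta_{b_k}$. If $z\notin A_k+B_k$, then each such $x$ has $x\notin A_k$ or $z-x\notin B_k$. The ball then has volume at most $\sigma_k$, which is false for large $k$. So $\lambda_k$ vanishes on a fixed neighbourhood of $z_0$ for large $k$.

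**Step 2: a transfer principle.** Fix a set $I$ of $m$ coordinates, where $1\le m\le n$. Let $F_r$ be the set of points of $\Delta_r$ whose positive coordinates are exactly those in $I$. It is a relatively open face of dimension $m-1$.

**Claim.** *Let $U\subset F_1$ be relatively open and let $\theta\in(0,1)$. Let $\pi_0$ be a finite measure on $\{\text{vertices of }\overline{F_a}\}\times F_b$, and let $\pi_1$ be a finite measure on $F_a\times F_b$. Suppose that:*

- *the image of $\pi_0+\pi_1$ under $(x,y)\mapsto x+y$ is Lebesgue measure on $U$;*
- *the first marginal of $\pi_1$ has density at most $c_1$;*
- *the second marginal of $\pi_0+\pi_1$ has density at most $c_2$.*

*Then*
$$\lambda(U)\le c_1\theta^{m-n}\mu(F_a)+c_2(1-\theta)^{m-n}\nu(F_b). \tag{4}$$

*Proof of the Claim.* Fix $\tau>0$ and a relatively open set $\Omega$ with compact closure in $U$. Restrict $\pi_0$ and $\pi_1$ to $\{x+y\in\Omega\}$.

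We first move their supports away from the boundaries of the faces. This is unnecessary if $m=1$. Choose a closed ball $G$ about $0$ in the direction space of $F_1$, so small that $a\overline\Omega+G\subset F_a$ and $b\overline\Omega-G\subset F_b$. Discard mass at most $\tau|G|$ from $\pi_0+\pi_1$, so that $y$ stays in a compact subset of $F_b$ and, for $\pi_1$, $x$ stays in a compact subset of $F_a$.

Let $\zeta$ be the image of the discarded part under addition. Add to $\pi_1$ the distribution of $(az+v,\,bz-v)$, where $z$ is distributed according to $\zeta$ and $v$ is independent and uniform in $G$. Both marginals of the added measure have density at most $\tau$.

The hypotheses now hold with $\Omega$, $c_1+\tau$ and $c_2+\tau$. Moreover, the two marginals in question are supported on compact sets $\Omega_a\subset F_a$ and $\Omega_b\subset F_b$.

Delete one coordinate belonging to $I$, and write points as
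$$(x,u,w)\in\mathbb R^{m-1}\times\mathbb R\times\mathbb R^{n-m},$$
where $(u,w)$ are the coordinates outside $I$. Each $F_r$ becomes an open simplex in $\mathbb R^{m-1}$. Put $H_\rho=[0,\rho]^{n-m+1}$. For small $\rho>0$ and large $k$ we have $\Omega_a\times H_\rho\subset\Delta_a$ and $\Omega_b\times H_\rho\subset\Delta_{b_k}$. Define
$$f(x,w)=\big|\{u\in[0,\rho]:(x,u,w)\notin A_k\}\big|.$$
Define $g$ and $h$ in the same way from $B_k$ and $A_k+B_k$.

Any compact sets $P,P'\subset\mathbb R$, possibly empty, satisfy
$$|[0,\rho]\setminus(P+P')|\le|[0,\rho]\setminus P|+|[0,\rho]\setminus P'|.$$
This is trivial if $P$ misses $[0,\rho]$. Otherwise let $u_0=\min(P\cap[0,\rho])$, and use $u_0\le|[0,\rho]\setminus P|$ and $P+P'\supset u_0+P'$. Applied to fibres, this gives the infimum-convolution bound
$$h(x+y,w)\le f(x,\theta w)+g(y,(1-\theta)w).$$
If $x$ is a vertex of $\overline{F_a}$, then $(x,0,0)\in A_k$, so we also have
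$$h(x+y,w)\le g(y,w).$$
Integrate the first bound against $\pi_1$ and the second against $\pi_0$. Add them and integrate over $w\in[0,\rho]^{n-m}$. Changing variables in $w$, and using $1\le(1-\theta)^{m-n}$, we obtain
$$\lambda_k(\Omega\times H_\rho)\le(c_1+\tau)\theta^{m-n}\mu_k(\Omega_a\times H_\rho)+(c_2+\tau)(1-\theta)^{m-n}\nu_k(\Omega_b\times H_\rho).$$

Since $\lambda_k$ lives in the nonnegative orthant, the left side is at least the $\lambda_k$-measure of the open set $\Omega\times(-\rho,\rho)^{n-m+1}$. The sets on the right are compact. Let $k\to\infty$, using the portmanteau theorem, and then let $\rho\to0$. This gives
$$\lambda(\Omega)\le(c_1+\tau)\theta^{m-n}\mu(F_a)+(c_2+\tau)(1-\theta)^{m-n}\nu(F_b).$$
Letting $\tau\to0$ and $\Omega\uparrow U$ proves the Claim.

**Step 3: $\mu=0$.** Apply Proposition 5 to $\overline{F_1}$. Let $\pi_0$ and $\pi_1$ be $|F_1|$ times the law of $(aX,bY)$, restricted to the events $E$ and $E^c$ respectively. The Claim applies with
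$$U=F_1,\qquad c_1=(1-p)a^{1-m},\qquad c_2=b^{1-m}.$$
Taking $\theta=a$ gives
$$\lambda(F_1)\le(1-p)a^{1-n}\mu(F_a)+b^{1-n}\nu(F_b).$$
Sum over all proper faces and use Step 1:
$$\|\lambda\|\le(1-p)a^{1-n}\|\mu\|+b^{1-n}\|\nu\|.$$
Together with (3), this forces
$$\mu=0,\qquad\|\nu\|=1,\qquad\|\lambda\|\ge b^{1-n}. \tag{5}$$

**Step 4: (5) is impossible.** We show that for each proper face there is $c<1$ with
$$\lambda(F_1)\le c\,b^{1-n}\nu(F_b). \tag{6}$$
Summing (6) over the finitely many faces contradicts (5).

If $m<n$, use the measures from Step 3 and let $\theta\to0$ in (4). Since $\mu=0$, this gives (6) with $c=b^{n-m}$.

Now let $m=n$. Choose $y_k\in B_k\cap\overline{F_{b_k}}$, and assume $y_k\to y_*$. The set $W=y_*+F_a$ is nonempty and relatively open in $F_1$. Each point of $W$ has a neighbourhood $O$ such that, for large $k$, we have $z-y_k\in\Delta_a$ for all $z\in O\cap\Delta_{a+b_k}$. If such a $z$ is not in $A_k+B_k$, then $z-y_k\notin A_k$. Hence $\lambda_k(O)\le\|\mu_k\|\to0$. It follows that $\lambda(W)=0$.

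Fix $z_0\in W$. Write the other points of $F_1$ as $z=z_0+r(v-z_0)$, with $v$ in the relative boundary of $F_1$ and $0<r<1$. Choose $r_0\in(0,1)$ so that all points with $r\le r_0$ lie in $W$. Let $U=\{r_0<r<1\}$, so that $\lambda(F_1)=\lambda(U)$. For small $\tau>0$, define functions on $[r_0,1]$ by
$$\psi(r)=\big(1-(1+\tau)(1-r^{n-1})\big)^{1/(n-1)},\qquad \chi(r)=\frac{r-b\psi(r)}a.$$
Both fix $1$, and both tend to the identity in $C^1[r_0,1]$ as $\tau\to0$. Fix $\tau$ so small that both are positive and have positive derivative on $[r_0,1]$.

Let $z_\psi$ and $z_\chi$ be obtained from $z$ by replacing $r$ with $\psi(r)$ and $\chi(r)$. These define injective maps $U\to F_1$ with $az_\chi+bz_\psi=z$. In these polar coordinates, volume is the product of $d(r^{n-1})$ and a measure in $v$. So $z\mapsto z_\psi$ multiplies volume by exactly $1+\tau$, and $z\mapsto z_\chi$ multiplies it by a factor bounded away from zero.

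Take $\pi_0=0$, and let $\pi_1$ be the image of Lebesgue measure on $U$ under $z\mapsto(az_\chi,bz_\psi)$. The Claim applies with some $c_1<\infty$ and with $c_2=b^{1-n}/(1+\tau)$. Since $\mu=0$, we obtain (6) with $c=1/(1+\tau)$. ∎

## 4. Proof of Theorem 1(a)

Cutting two sets into pieces of matching volume is classical, and [FHT] does so repeatedly with $n+1$ cones. We need to match arbitrarily many cones at once. For this we use the variational argument for semi-discrete transport of Aurenhammer, Hoffmann and Aronov [AHA].

**Lemma 7.** *Let $\xi_1,\dots,\xi_N\in\mathbb R^n$ be distinct. For $w\in\mathbb R^N$ put*
$$C_i(w)=\{x:\ \xi_i\cdot x-w_i\ge\xi_j\cdot x-w_j\text{ for all }j\}.$$
*Let $A,B$ be compact with $|B|>0$, and suppose each $A_i=A\cap C_i(0)$ has positive volume. Then there are compact sets $B_i\subset B$ with $|B_i|/|A_i|=|B|/|A|$ and*
$$D(A,B)\ge\sum_iD(A_i,B_i).$$

*Proof.* For each $w$, the cells $C_i(w)$ cover $\mathbb R^n$ and overlap in null sets. Let $m_i=|A_i||B|/|A|$, and consider
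$$\Psi(w)=\int_B\max_j(\xi_j\cdot y-w_j)\,dy+\sum_jm_jw_j.$$
Since $\sum m_j=|B|$, adding a constant to all the $w_j$ does not change $\Psi$. On the set $\{\min_jw_j=0\}$ the integral is bounded below, so $\Psi(w)\to\infty$ as $|w|\to\infty$ there. Hence $\Psi$ has a global minimiser $w$. By dominated convergence, $\partial_i\Psi(w)=m_i-|B\cap C_i(w)|$. So $B_i=B\cap C_i(w)$ has volume $m_i$.

Adding the defining inequalities shows that $tA_i+(1-t)B_i\subset C_i((1-t)w)$. These subsets of $tA+(1-t)B$ therefore overlap in null sets. Finally, $\sum_i\Phi(|A_i|,|B_i|)=\Phi(|A|,|B|)$ by homogeneity. ∎

Fix $\varepsilon\in(0,\kappa)$. We show that, for small $d$, all compact sets with $e(A,B)<d$ satisfy
$$D(A,B)\ge(\kappa-\varepsilon)|\operatorname{co}(A)\setminus A|. \tag{7}$$

This implies Theorem 1(a). Indeed, normalise $|A|=|B|=1$ in (1), and choose compact $A_k\subset A$ and $B_k\subset B$ with volumes tending to $1$. By adding to $A_k$ the first $k$ points of a dense sequence in $A$, we ensure $|\operatorname{co}(A_k)|\to|\operatorname{co}(A)|$. Both $e(A_k,B_k)$ and $D(A_k,B_k)$ are at most $\delta+o(1)$, so we may apply (7) and let $k\to\infty$.

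**Reduction to a simplicial hull.** For any $s>0$ there is a finite set in general position, within distance $s$ of $A$, whose convex hull contains $A$. Adding it to $A$ preserves $|A|$ and can only enlarge $\operatorname{co}(A)$. By compactness, it changes $|tA+(1-t)B|$ by $o(1)$ as $s\to0$. So in proving (7) we may assume that $K=\operatorname{co}(A)$ is a polytope all of whose facets are simplices. Its vertices belong to $A$.

**Filling the core.** Take $\eta$ from Proposition 6, and fix $\zeta\in(0,1)$ with $1-(1-\zeta)^n\le\eta$. Let $\omega>0$ be small. For small $d$, Theorem FJ gives, after translating $B$, a convex set $M\supset K\cup B$ with $|M\setminus A|+|M\setminus B|\le\omega$. Place the origin at the centroid of $K$, so that $\pm K/n\subset K$. Put
$$A'=A\cup(1-\zeta)K.$$

We claim that $tA'+(1-t)B=tA+(1-t)B$. Let $z\in t(1-\zeta)K+(1-t)B$, so that $z\in(1-t\zeta)M$. For each $u\in(t\zeta/n)K$, the points
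$$x=z+(1-t)u,\qquad y=z-tu$$
lie in $M$ and satisfy $tx+(1-t)y=z$. If $z\notin tA+(1-t)B$, then every such $u$ has $x\in M\setminus A$ or $y\in M\setminus B$. This gives
$$(t\zeta/n)^n|K|\le\big((1-t)^{-n}+t^{-n}\big)\omega.$$
Since $|K|\ge1-d$, this is false for small $\omega$ and $d$. The claim follows.

The volumes of $A$, $A'$ and $B$ are within $d+\omega$ of $1$. Also $\partial_1\Phi(1,1)=t\ge\kappa$, because $p\le1$. So for small $\omega$ and $d$ we have $\big||B|/|A'|-1\big|\le\eta$ and
$$D(A,B)-D(A',B)=\Phi(|A'|,|B|)-\Phi(|A|,|B|)\ge(\kappa-\varepsilon)|A'\setminus A|. \tag{8}$$

**Cutting into simplices.** Write $K=\{x:\xi_i\cdot x\le1\text{ for all }i\}$, with one inequality for each facet. Then $T_i=K\cap C_i(0)$ is the simplex spanned by the origin and the $i$th facet. The set $A_i'=A'\cap C_i(0)$ lies in $T_i$ and contains its vertices. It also contains $(1-\zeta)T_i$, so $|T_i\setminus A_i'|\le\eta|T_i|$.

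Apply Lemma 7 to $A'$ and $B$, and then Proposition 6 to each pair of pieces:
$$D(A',B)\ge\sum_iD(A_i',B_i)\ge(\kappa-\varepsilon)\sum_i|T_i\setminus A_i'|=(\kappa-\varepsilon)|K\setminus A'|.$$
Adding (8) proves (7). ∎

## 5. Sharpness and the dependence on $t$

*Proof of Theorem 1(b).* For $x\in[0,\infty)^n$ let
$$\varphi(x)=\sum_{i=1}^n\{x_i/a\},$$
where braces denote fractional part. This function is bounded, lower semicontinuous and subadditive. It vanishes at the vertices of $S_a$. Its mean over $S_r$ is $\bar\varphi(r)=r/a-\mathbb EJ_{r/a}$. By (2),
$$\bar\varphi(a)=1,\qquad 1+\bar\varphi(b)-\bar\varphi(1)=p.$$

Put $c=\bar\varphi(b)-b/a$. For small $s>0$, define compact subsets of the $n$-dimensional prism $S_1\times\mathbb R$ by
$$A=\Big\{(x,u):\frac{s\varphi(ax)}a\le u\le1\Big\},\qquad B=\Big\{(y,u):\frac{s\varphi(by)}b\le u\le1+\frac{sc}b\Big\}.$$
Normalise volume so that $|S_1|=1$. Then $|A|=|B|=1-s/a$. Also $\operatorname{co}(A)=S_1\times[0,1]$, so $|\operatorname{co}(A)\setminus A|=s/a$. By subadditivity,
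$$aA+bB\subset\{(z,u)\in S_1\times\mathbb R:\ s\varphi(z)\le u\le1+sc\}.$$
The right side has volume $1+sc-s\bar\varphi(1)=1-s/a+sp$. Hence
$$\delta|A|\le sp=\kappa\,|\operatorname{co}(A)\setminus A|.$$
Thus $\delta\to0$ as $s\to0$, and $\delta>0$ by part (a). If $t=1/2$, then $c=0$ and $A=B$. ∎

*Proof of Corollary 2.* Exchange the roles of the two sets in Theorem 1. Since $\kappa_n(1-t)=n(1-t)t^{n-1}$, this gives the bound for $B$ and its optimality.

For $A$, let $\ell=\lfloor1/(2t)\rfloor$, so that $\ell\ge1/(4t)$ and $\ell+1>1/(2t)$. For $1\le j\le \ell$, the numbers $u=1-jt$ and $v=1-jt/(1-t)$ satisfy $u\ge1/2$, $v\ge0$ and $u-v\ge jt^2$. Hence $u^{n-1}-v^{n-1}\ge u^{n-2}(u-v)\ge2^{2-n}jt^2$, and
$$p_n(t)\ge n2^{2-n}t^2\,\frac{\ell(\ell+1)}2>n2^{-n-2}.$$
Theorem 1(a) now gives the bound for $A$. The power of $t$ is optimal by Theorem 1(b), since $\kappa_n(t)\le t$. ∎

**Remark.** Theorem 1(a) can fail with $\varepsilon=0$, however small $\delta$ is. Take $t=1/2$ and
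$$A=B=\Big\{x\in[0,\infty)^n:\sum x_i\le1-s\Big\}\cup\{e_1,\dots,e_n\}.$$
For small $s>0$, strict convexity of $u\mapsto u^n$ gives
$$\delta|A|=\frac n{2^n}\cdot\frac{(1-s)^n-(1-2s)^n}{n!}<\frac n{2^n}\cdot\frac{1-(1-s)^n}{n!}=\kappa_n(1/2)\,|\operatorname{co}(A)\setminus A|.$$
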